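\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,esint,a4wide}
\DeclareMathOperator{\dv}{div}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\data}{\mathit{data}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Calder\'on--Zygmund type estimate for unsteady power-law fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Calder\'on--Zygmund estimates for the unsteady $p$-Stokes system with $p>\frac{2n}{n+2}$, in the interior and in the whole space. In two dimensions they hold for every finite exponent $s>p$. In three dimensions they hold for $p<s<\min\{3p,6(p-1)\}$. For a merely measurable stress we obtain higher integrability of the gradient in every dimension. The interior results extend to the system with convection when $p\ge\frac{3n+2}{n+2}$. The proof uses an intrinsic stopping time argument that includes the pressure, and comparison with periodic flows.
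\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the integrability of the velocity gradient in the unsteady $p$-Stokes system
\[
u_t-\dv\big(b(z)|Du|^{p-2}Du\big)+\na\pi=-\dv\big(|F|^{p-2}F\big),\qquad \dv u=0 .
\]
Here $Du$ is the symmetric part of $\na u$, $\pi$ is the pressure and $p>\frac{2n}{n+2}$. The coefficient $b$ lies between two positive constants and has vanishing mean oscillation. The system describes the slow motion of an incompressible power-law fluid.

Our goal is the implication
\begin{equation}\label{goal}
F\in L^s_{\rm loc}\ \Rightarrow\ \na u\in L^s_{\rm loc}\quad\text{for all}\quad p<s<s_*,\qquad
s_*=\begin{cases}\infty&\text{if } n=2,\\ \min\{3p,6(p-1)\}&\text{if } n=3.\end{cases}
\end{equation}
It is proved in Theorem~\ref{thmCZ}. To our knowledge, for $p\ne2$ it was open for every $s>p$. The first step is Theorem~\ref{thmHI}, which gives a small gain of integrability in every dimension and assumes only growth and coercivity of the stress. Theorem~\ref{thmG} is the scaling invariant estimate $\|\na u\|_{L^s}\le c\|F\|_{L^s}$ in the whole space. Corollary~\ref{corNS} adds convection and lower order stresses.

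We start from the scheme used by Kim \cite{Kim} for the parabolic double-phase system, which develops the methods of \cite{AM,KL}. A stopping time argument selects intrinsic cylinders on which the source term is small. Each cylinder is scaled to unit size, where the solution is compared with a solution of a homogeneous problem. A previously established higher integrability result is applied to the scaled comparison map, and serves as the starting point of its regularity estimate.

The pressure obstructs this scheme, because it is nonlocal in space and has no regularity in time. We make three changes. First, a part of the pressure is put into the stopping time functional, and the remaining harmonic part is absorbed into the velocity by the decomposition of Wolf \cite{W}. Second, the comparison map solves a periodic problem instead of a Dirichlet problem, so that its pressure is controlled by its stress. Third, we show that the comparison map has twice the integrability in time that is known beforehand. The use of higher integrability in \cite{Kim} can then be iterated: the estimate up to an exponent $s$ yields the estimate below $\min\{2s,s_*\}$.

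The third step does not differentiate the system. It rests on a convexity inequality for the energy, of the kind used for time regularity of evolution inequalities in \cite{Sa}, and on a lower bound for the one-sided maximal function, see \cite{Le}. Once the time derivative is estimated, we treat it as a source term on each time slice, as in \cite{KMS,NS}.

For the existence theory of power-law fluids we refer to \cite{La,MNRR,W}. For steady flows, higher integrability goes back to \cite{GM}. The steady Calder\'on--Zygmund theory is due to Diening and Kaplick\'y \cite{DK}, see also \cite{DKS}. It covers all finite $s$ if $n=2$ and, up to endpoint refinements, $s<3p$ if $n=3$. Thus \eqref{goal} reaches the steady range if $n=2$ or $p\ge2$. For unsteady flows, $L^s$ estimates are known for linear Stokes systems, with $s$ near $2$ for measurable coefficients \cite{KMS} and with general $s$ for VMO coefficients \cite{DP}. For nonlinear stresses, \cite{KMS} proves H\"older continuity of the gradient of planar periodic flows with nondegenerate viscosity and regular forcing, and \cite{BKP} improves the regularity in the time variable.

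For parabolic systems without pressure, higher integrability was proved in \cite{KL} and the Calder\'on--Zygmund estimate for the $p$-Laplace system in \cite{AM}. General systems were treated in \cite{DMS,Sc} for $s$ up to slightly above $p+\frac4n$. Recent results for data in non-divergence form are in \cite{ABDM,AnM}.

\section{Notation and main results}

\subsection{Notation}
Throughout, $n\ge2$, $\frac{2n}{n+2}<p<\infty$ and $p'=\frac p{p-1}$. For $z_0=(x_0,t_0)\in\RR^{n+1}$ and $\rho,\la>0$, the intrinsic cylinder is
\[
Q^\la_\rho(z_0)=B_\rho(x_0)\times(t_0-\la^{2-p}\rho^2,t_0+\la^{2-p}\rho^2).
\]
If $Q=Q_\rho^\la(z_0)$, then $jQ=Q_{j\rho}^\la(z_0)$. We drop $\la$ if $\la=1$ and $z_0$ if $z_0=0$, so that $Q_\rho=B_\rho\times I_\rho$ with $I_\rho=(-\rho^2,\rho^2)$. The mean of $f$ over $E$ is $f_E=\fint_Ef$. For matrices we write
\[
\mA(\xi)=|\xi|^{p-2}\xi,\qquad (\dv T)_i=\sum_j\pa_jT_{ij},\qquad \mP T=\Delta^{-1}\dv\dv T .
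\]
The operator $\mP$ acts in the space variable. It is bounded on $L^r$ for $1<r<\infty$, both on $\RR^n$ and on a torus.

\subsection{Main results}
We consider the system
\begin{equation}\label{sys}
u_t-\dv S+\na\pi=-\dv\mA(F),\qquad\dv u=0\qquad\text{in }Q_2,
\end{equation}
where $F\in L^p(Q_2,\RR^{n\times n})$. The stress $S$ is a measurable field of symmetric matrices such that
\begin{equation}\label{meas}
S:Du\ge\nu|Du|^p,\qquad|S|\le L|Du|^{p-1}
\end{equation}
for constants $0<\nu\le L$. For large exponents we assume the power law
\begin{equation}\label{law}
S=b(z)\mA(Du),\qquad\nu\le b\le L,\qquad\lim_{r\to0^+}\omega_b(r)=0 .
\end{equation}
Here $\omega_b(r)$ is the supremum of $\fint_{B\times J}|b-b_{B\times J}|\,dz$ over all $B\times J\subset Q_2$, where $B$ is a ball of radius at most $r$ and $J$ is an interval of length at most $2r^2$. We write $\data=(n,p,\nu,L)$.

\begin{definition}
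A map $u\in L^\infty(I_2;L^2(B_2,\RR^n))\cap L^p(I_2;W^{1,p}(B_2,\RR^n))$ with $\dv u=0$ is a weak solution to \eqref{sys} if
\[
\iint_{Q_2}\big(-u\cdot\varphi_t+(S-\mA(F)):\na\varphi\big)\,dz=0
\]
for all $\varphi\in C_0^\infty(Q_2,\RR^n)$ with $\dv\varphi=0$.
\end{definition}

No boundary condition is imposed and nothing is assumed about the pressure. The system and \eqref{meas} are invariant under the scaling
\begin{equation}\label{scal}
(u,F,S)\ \longmapsto\ \Big(\frac u{\la\rho},\frac F\la,\frac S{\la^{p-1}}\Big)(x_0+\rho x,t_0+\la^{2-p}\rho^2t).
\end{equation}
We first record the steady estimate that will be used.

\begin{theorem}[\cite{DK}, Steady estimate]\label{steady}
Let $n=2$ and $p\le\sigma<\infty$, or $n=3$ and $p\le\sigma<3p$. Let $G\in L^{\sigma/(p-1)}(B_{2\rho})$ be symmetric, and let $v\in W^{1,p}(B_{2\rho},\RR^n)$ be a weak solution to $-\dv\mA(Dv)+\na\pi=\dv G$, $\dv v=0$. Then, with $c=c(n,p,\sigma)$,
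\[
\fint_{B_\rho}|Dv|^\sigma\,dx\le c\Big(\fint_{B_{2\rho}}|Dv|^p\,dx\Big)^{\frac\sigma p}+c\fint_{B_{2\rho}}|G|^{\frac\sigma{p-1}}\,dx .
\]
\end{theorem}

Our first two results are local. In both, $M$ is a number such that
\[
\|u\|_{L^\infty(I_2;L^2(B_2))}+\|\na u\|_{L^p(Q_2)}+\|F\|_{L^s(Q_2)}\le M .
\]

\begin{theorem}\label{thmHI}
There exists $\ep_0=\ep_0(\data)\in(0,1]$ with the following property. If $u$ is a weak solution to \eqref{sys} with \eqref{meas} and $p\le s\le p+\ep_0$, then
\[
\|\na u\|_{L^s(Q_1)}\le c(\data,s,M).
\]
\end{theorem}

\begin{theorem}\label{thmCZ}
Let $n\in\{2,3\}$ and $p\le s<s_*$, with $s_*$ as in \eqref{goal}. If $u$ is a weak solution to \eqref{sys} with \eqref{law}, then
\[
\|\na u\|_{L^s(Q_1)}\le c(\data,s,\omega_b,M).
\]
\end{theorem}

\begin{remark}
The norm of $u$ in $L^\infty(I_2;L^2(B_2))$ cannot be removed from $M$. Indeed, if $h$ is a harmonic quadratic polynomial, then $a(t)\na h(x)$ is a solution with $b=1$ and $F=0$ for every bounded $a$. We do not claim that $s_*$ is optimal for $n=3$, and we do not treat estimates up to a no-slip boundary.
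\end{remark}

In the whole space the estimate is linear. After extension by zero, it applies to the Cauchy problem with zero initial velocity.

\begin{theorem}\label{thmG}
Let $u\in L^\infty(\RR;L^2(\RR^n))$ with $\na u\in L^p(\RR^{n+1})$ be a weak solution to \eqref{sys} in every cylinder. Suppose that \eqref{meas} holds and $p<s\le p+\ep_0$, or that $n\in\{2,3\}$, $S=\mA(Du)$ and $p<s<s_*$. Then
\[
\|\na u\|_{L^s(\RR^{n+1})}\le c(\data,s)\|F\|_{L^s(\RR^{n+1})}.
\]
\end{theorem}

Finally, for a constant $\kappa\ge0$ we consider
\begin{equation}\label{NS}
u_t+\kappa\dv(u\otimes u)-\dv(S+S')+\na\pi=-\dv\mA(F),\qquad\dv u=0\qquad\text{in }Q_2 .
\end{equation}
We assume that for each $\epsilon>0$ there is $c_\epsilon$ with $|S'|\le\epsilon|Du|^{p-1}+c_\epsilon$. This covers the models of Carreau, Ladyzhenskaya, Smagorinsky and Herschel--Bulkley. Weak solutions are defined as above.

\begin{corollary}\label{corNS}
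Let $u$ be a weak solution to \eqref{NS}, where $p\ge\frac{3n+2}{n+2}$ if $\kappa>0$. Let $n$, $S$ and $s$ be as in Theorem~\ref{thmHI} or as in Theorem~\ref{thmCZ}. If $F\in L^s_{\rm loc}(Q_2)$, then $\na u\in L^s_{\rm loc}(Q_2)$.
\end{corollary}

\section{Comparison estimates}

In this section the pressure is a function and the intrinsic cylinder has been scaled to a fixed size. Let $\alpha=\min\{1,p-1\}$, and let $c_0=c_0(\data)$ be the constant that will be fixed in Lemma~\ref{pressure}. We call $(w,T,\pi,f)$ \emph{admissible} in a cylinder $B\times J$ if $w\in L^p(J;W^{1,p}(B))$, $T,\pi\in L^{p'}(B\times J)$, $0\le f\in L^p(B\times J)$,
\begin{equation}\label{adm1}
w_t=\dv(T-\pi I),\qquad\dv w=0
\end{equation}
in the sense of distributions, and
\begin{equation}\label{adm2}
|T|\le c_0(|\na w|+f)^{p-1},\qquad T:\na w\ge c_0^{-1}|Dw|^p-c_0f^\alpha(|\na w|+f)^{p-\alpha}.
\end{equation}
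We say that it \emph{has coefficient} $b$ if, in addition, $\nu\le b\le L$ and
\begin{equation}\label{adm3}
|T-b\mA(Dw)|\le c_0f^\alpha(|\na w|+f)^{p-1-\alpha}.
\end{equation}
These conditions are preserved by \eqref{scal}, if $w$ is scaled like $u$, $f$ like $F$, and $T,\pi$ like $S$.

\begin{lemma}\label{normal}
Let $(w,T,\pi,f)$ be admissible in $Q_5$. Suppose that $a\ge p$ and
\[
\|\na w\|_{L^a(Q_5)}+\|T\|_{L^{a/(p-1)}(Q_5)}+\|\pi\|_{L^{a/(p-1)}(Q_5)}\le K .
\]
Then $w$ and $\pi$ can be modified, without changing $\na w$ or admissibility, so that
\[
\|w\|_{L^1(Q_5)}\le c\|\na w\|_{L^1(Q_5)},\qquad
\|w\|_{L^a(Q_5)}+\|w\|_{L^\infty(I_5;L^2(B_4))}+\|\pi\|_{L^{a/(p-1)}(Q_5)}\le c(n,p,a,K).
\]
Moreover, for $\zeta\in C_0^\infty(B_5)$,
\begin{equation}\label{energy}
\frac12\frac d{dt}\int\zeta^2|w|^2\,dx+\int\zeta^2T:\na w\,dx=-\int(T-\pi I):(w\otimes\na\zeta^2)\,dx .
\end{equation}
\end{lemma}

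\begin{proof}
Fix $\eta\in C_0^\infty(B_1)$ with integral one and put $\bar w(t)=\int w\eta\,dx$. By \eqref{adm1}, $\bar w'=-\int(T-\pi I)\na\eta\,dx$, and this has norm at most $cK$ in $L^{a/(p-1)}(I_5)$. We replace $w$ by $w-\bar w(t)$ and $\pi$ by $\pi+\bar w'(t)\cdot x$. This preserves \eqref{adm1}, and the Poincar\'e inequality on time slices gives the bounds in $L^1$ and $L^a$.

We have $\zeta w\in L^p(I_5;W_0^{1,p})$, $(\zeta w)_t\in L^{p'}(I_5;W^{-1,p'})$ and $W^{1,p}\subset L^2$. Hence $\zeta w\in C(\overline{I_5};L^2)$ and \eqref{energy} holds. It shows that the variation of $\int\zeta^2|w|^2dx$ over $I_5$ is at most $c(K)$. Since $\|w(t)\|_{L^2}\le c\|\na w(t)\|_{L^p}\le cK$ on a set of times of positive measure, the bound in $L^\infty(I_5;L^2(B_4))$ follows.
\end{proof}

\subsection{Measurable case}
The following reverse H\"older inequality allows the pressure to be large.

\begin{proposition}\label{prop1}
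Let $\delta\in(0,1)$ and let $(w,T,\pi,f)$ be admissible in $Q_5$ with
\[
\fint_{Q_5}\big(|\na w|+\delta|\pi|^{\frac1{p-1}}+\delta^{-1}f\big)^p\,dz\le1 .
\]
Then, with $c=c(\data)$ and $c_\delta=c_\delta(\data,\delta)$,
\[
\iint_{Q_1}|\na w|^p\,dz\le c\delta^\alpha+c_\delta\iint_{Q_5}|\na w|\,dz .
\]
\end{proposition}

\begin{proof}
We have $\|f\|_{L^p}\le c\delta$, $\|\na w\|_{L^p}+\|T\|_{L^{p'}}\le c$ and $\|\pi\|_{L^{p'}}\le c_\delta$. Apply Lemma~\ref{normal} with $a=p$. In \eqref{energy} take $\zeta\in C_0^\infty(B_4)$ with $\zeta=1$ on $B_1$, multiply by a nonnegative $\chi\in C_0^\infty(I_4)$ with $\chi=1$ on $I_1$, and integrate. By \eqref{adm2}, H\"older's inequality and Korn's inequality in $B_1$,
\[
\iint_{Q_1}|\na w|^p\,dz\le c\delta^\alpha+c\|w\|_{L^2}^2+c_\delta\|w\|_{L^p}+c\|w\|_{L^p}^p,
\]
where the norms are taken over $Q_4$. The Gagliardo--Nirenberg inequality gives $\|w\|_{L^{p(n+2)/n}(Q_4)}\le c_\delta$, and $\frac{p(n+2)}n>\max\{2,p\}$. Interpolating with $L^1$, we bound the last three terms by $c_\delta\|\na w\|_{L^1(Q_5)}^\theta$ for some $\theta=\theta(n,p)\in(0,1)$. By Young's inequality this is at most $\delta+c_\delta\|\na w\|_{L^1(Q_5)}$.
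\end{proof}

\subsection{Power-law case}
The purpose of this subsection is the next comparison estimate.

\begin{proposition}\label{prop2}
Let $n\in\{2,3\}$ and $p<s_0<\sigma<\min\{2s_0,s_*\}$. Suppose that Theorem~\ref{thmCZ} holds for the exponent $s_0$. For each $\epsilon>0$ there exists $\delta=\delta(\data,s_0,\epsilon)\in(0,1)$ with the following property. If $(w,T,\pi,f)$ is admissible in $Q_5$, has coefficient $b$, and
\[
\fint_{Q_5}\big(|\na w|+|\pi|^{\frac1{p-1}}+\delta^{-1}f\big)^{s_0}\,dz\le1,\qquad\fint_{Q_5}|b-b_{Q_5}|\,dz\le\delta,
\]
then there is a map $v$ such that
\[
\|\na w-\na v\|_{L^p(Q_1)}\le\epsilon\qquad\text{and}\qquad\|\na v\|_{L^\sigma(Q_1)}\le c(\data,s_0,\sigma).
\]
\end{proposition}

In this subsection, $c$ and $\gamma$ depend only on $\data$, $s_0$ and $\sigma$, and may change from line to line. We normalize $w$ and $\pi$ by Lemma~\ref{normal} with $a=s_0$, and write
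\[
b_0=b_{Q_5},\qquad q=\frac{s_0}{p-1},\qquad\TT=\RR^n/(10\mathbb Z)^n .
\]
Note that $q>p'$, and that $q<6$ if $n=3$.

Let $\Gamma\in C_0^\infty(\TT\times\RR,\RR^{n\times n})$. Our comparison map is the solution to
\begin{equation}\label{per}
v_t-\dv(b_0\mA(Dv))+\na\Pi=\dv\Gamma,\qquad\dv v=0\qquad\text{in }\TT\times\RR
\end{equation}
that vanishes for very negative times. This is a gradient flow of the convex functional $\frac{b_0}p\int_\TT|Dv|^pdx$ in the space of solenoidal $L^2$ fields with mean zero. The source term is smooth, so by \cite[Chapter III]{Br} the solution exists and satisfies, locally in time,
\begin{equation}\label{qual}
v_t\in L^\infty_tL^2_x,\qquad\na v\in L^\infty_tL^p_x,\qquad\Pi=\mP(b_0\mA(Dv)+\Gamma)\in L^\infty_tL^{p'}_x .
\end{equation}
We use only the finiteness of these norms.

\begin{lemma}\label{compare}
If $\delta=\delta(\data,s_0,\epsilon)$ is small enough, then $\Gamma$ can be chosen so that $\dv\Gamma=0$ in $Q_2$, $\|\na w-\na v\|_{L^p(Q_1)}\le\epsilon$, and
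\begin{equation}\label{start}
\|v\|_{L^\infty(\RR;L^2(\TT))}+\|\mA(Dv)\|_{L^q(Q_2)}+\|\Pi\|_{L^q(Q_2)}\le c .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mB$ be the Bogovski\u\i\ operator of the annulus $O=B_4\setminus\overline{B_3}$. It satisfies $\dv\mB h=h$ if $h$ has mean zero. For $1<r<\infty$ it is bounded from $L^r(O)$ to $W_0^{1,r}(O)$ and from $(W^{1,r'}(O))^*$ to $L^r(O)$, see \cite{GHH}. Take $\zeta\in C_0^\infty(B_4)$ with $\zeta=1$ near $\overline{B_3}$, and $\chi\in C_0^\infty(I_4)$ with $\chi=1$ on $I_3$. Put
\[
W=\zeta w-\mB(\na\zeta\cdot w),\qquad U=\chi W,
\]
and regard $U$ as a map on $\TT\times\RR$. It is solenoidal and supported in $B_4$, so it has mean zero at each time. Also $U=w$ in $Q_3$, and Lemma~\ref{normal} gives $\|\na U\|_{L^{s_0}}+\|W\|_{L^\infty_tL^2_x}\le c$.

With $\Sigma=T-\pi I$, equation \eqref{adm1} gives
\[
U_t=\dv(\chi\zeta\Sigma)+R,\qquad R=\chi'W-\chi\Sigma\na\zeta-\chi\mB(\na\zeta\cdot\dv\Sigma).
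\]
The field $R$ vanishes in $Q_3$ and has mean zero in space. Its first term is bounded in $L^\infty_tL^2_x$ and the other two are bounded in $L^q$. Since $W^{1,2}(\TT)\subset L^q(\TT)$, the field $G'=\na\Delta^{-1}R$ satisfies $\dv G'=R$ and $\|G'\|_{L^q}\le c$. Therefore
\begin{equation}\label{Ueq}
U_t-\dv(b_0\mA(DU))+\na(\chi\zeta\pi)=\dv(G+G'),\qquad G=\chi\zeta T-b_0\mA(DU),
\end{equation}
and $\|G\|_{L^q}\le c$. In $Q_3$ we have $G=(T-b\mA(Dw))+(b-b_0)\mA(Dw)$. By \eqref{adm3}, H\"older's inequality and $|b-b_0|\le L$,
\[
\|G\|_{L^{p'}(Q_3)}\le c\delta^\alpha+c\delta^{\frac1{p'}-\frac1q}\le c\delta^\theta,\qquad\theta=\min\Big\{\alpha,\frac1{p'}-\frac1q\Big\}>0 .
\]

Let $\Gamma$ be a space-time mollification of $G\mathbf 1_{Q_3^c}+G'$. The divergence of the latter field vanishes in $Q_3$. If the mollification radius is small enough, then
\[
\dv\Gamma=0\ \text{ in }Q_2,\qquad\|\Gamma\|_{L^q}+\|\Gamma\|_{L^{p'}}\le c,\qquad\|G+G'-\Gamma\|_{L^{p'}}\le c\delta^\theta .
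\]
Testing \eqref{per} with $v$ and using Korn's inequality on $\TT$, we get $\|v\|_{L^\infty_tL^2_x}+\|\na v\|_{L^p}\le c$. Testing the difference of \eqref{Ueq} and \eqref{per} with $U-v$, we then get
\[
\iint_{\TT\times\RR}(\mA(DU)-\mA(Dv)):(DU-Dv)\,dz\le c\delta^\theta .
\]
Since $DU$ and $Dv$ are bounded in $L^p$, the left side is at least $c^{-1}\|DU-Dv\|_{L^p}^{\max\{2,p\}}$. By Korn's inequality, $\|\na U-\na v\|_{L^p}\le\epsilon$ for small $\delta$.

Finally, we apply Theorem~\ref{thmCZ} with the exponent $s_0$ to $v$, with the constant coefficient $b_0$ and $\mA(F)=-\Gamma$. Using finitely many translates of $Q_2$ we obtain $\|\na v\|_{L^{s_0}(\TT\times I_2)}\le c$. The formula for $\Pi$ in \eqref{qual} now gives \eqref{start}.
\end{proof}

It remains to improve \eqref{start}. Since $s_*>2(p-1)$, we can fix $\bar\sigma$ with $\max\{\sigma,2(p-1)\}<\bar\sigma<s_*$. We put $\beta=\bar\sigma/(p-1)$. Then $\beta>2$, and $\beta<6$ if $n=3$.

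\begin{lemma}\label{slice}
Let $1\le r<r'\le3$. Let $\xi\in W^{1,p}(B_{r'})$ be a solenoidal weak solution to $-\dv\mA(D\xi)+\na\pi=h$ with $h\in L^2(B_{r'})$. Then
\[
\|\mA(D\xi)\|_{L^\beta(B_r)}\le c(r'-r)^{-\gamma}\big(\|\mA(D\xi)\|_{L^{p'}(B_{r'})}+\|h\|_{L^2(B_{r'})}\big).
\]
\end{lemma}

\begin{proof}
Let $\psi$ be the Newtonian potential with $\Delta\psi=h\mathbf 1_{B_{r'}}$, and put $G=2D\psi$. Then $\dv G-h$ is a gradient in $B_{r'}$, and $\|G\|_{L^\beta(B_3)}\le c\|G\|_{W^{1,2}(B_3)}\le c\|h\|_{L^2}$. Cover $B_r$ by balls of radius $(r'-r)/2$ centered in $B_r$ and apply Theorem~\ref{steady} with the exponent $\bar\sigma$.
\end{proof}

We need two more standard facts. For $0\le h\in L^1(\RR)\cap L^q(\RR)$ let $M^+h(t)=\sup_{\tau>t}\fint_t^\tau h$. The rising sun lemma of F.~Riesz gives
\[
\la|\{M^+h>\la\}|=\int_{\{M^+h>\la\}}h\,dt\ge\int_{\{h>\la\}}h\,dt .
\]
Multiplying by $q\la^{q-2}$ and integrating, we obtain the first inequality in
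\begin{equation}\label{sun}
(q')^{\frac1q}\|h\|_{L^q(\RR)}\le\|M^+h\|_{L^q(\RR)}\le c\|h\|_{L^q(\RR)} .
\end{equation}
The second is the maximal theorem. What matters below is that $q'>1$. The other fact is the iteration lemma \cite[Lemma 6.1]{G}.

\begin{lemma}\label{iter}
Let $\phi\ge0$ be bounded on $[r,r']$, and let $A,B\ge0$ and $\gamma>0$. If $\phi(r_1)\le\frac12\phi(r_2)+A(r_2-r_1)^{-\gamma}+B$ whenever $r\le r_1<r_2\le r'$, then $\phi(r)\le c(\gamma)(A(r'-r)^{-\gamma}+B)$.
\end{lemma}

The next lemma doubles the integrability in time.

\begin{lemma}\label{double}
The map $v$ of Lemma~\ref{compare} satisfies $\|Dv\|_{L^{2s_0}(I_1;L^{\bar\sigma}(B_1))}\le c$.
\end{lemma}

\begin{proof}
In this proof $S=b_0\mA(Dv)$. By \eqref{qual} and Lemma~\ref{slice}, $S\in L^\infty(I_2;L^2(B_2))$. Hence
\[
X(r)=\|S\|_{L^{2q}(I_r;L^2(B_r))}
\]
is finite for $r\le2$. Fix $1\le r_1<r_2\le2$, and put $d=r_2-r_1$ and $\rho_j=r_1+jd/3$ for $j=1,2$. Take $\zeta\in C_0^\infty(B_{\rho_2})$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{\rho_1}$ and $|\na\zeta|\le c/d$.

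\textit{Step 1: Splitting the pressure.} Let $\Pi_0=\mP(S\mathbf 1_{B_{r_2}})$, computed on $\RR^n$, and $\Pi_1=\Pi-\Pi_0$. Since $\dv\Gamma=0$ in $Q_2$, the function $\Pi_1(\cdot,t)$ is harmonic in $B_{r_2}$. Thus $V=v_t+\na\Pi_1$ is solenoidal and
\begin{equation}\label{Veq}
V=\dv(S-\Pi_0I)\qquad\text{in }Q_{r_2}.
\end{equation}
We define $Z=2(S-\Pi_0I)\na\zeta$ and
\[
e(t)=\|\zeta V(t)\|_{L^2},\quad\ell(t)=\|Z(t)\|_{L^2},\quad m(t)=\sup_{B_{\rho_2}}|\na^2\Pi_1(t)|,\quad E(t)=\frac{b_0}p\int\zeta^2|Dv(t)|^p\,dx .
\]
These functions are bounded, by \eqref{qual}. From \eqref{start}, the boundedness of $\mP$ and the interior estimates for harmonic functions,
\begin{equation}\label{lm}
\|m\|_{L^q(I_{r_2})}\le cd^{-\gamma},\qquad\|\ell\|_{L^{2q}(I_{r_2})}\le cd^{-1}X(r_2).
\end{equation}
We test \eqref{Veq} with $\zeta^2\xi$. For a.e.\ $t$ and all solenoidal $\xi\in W^{1,p}(B_{\rho_2})$ this gives
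\begin{equation}\label{test}
\int\zeta^2S(t):D\xi\,dx=-\int(\zeta V+Z)(t)\cdot\zeta\xi\,dx .
\end{equation}
The choice $\xi=v(t)$ and \eqref{start} yield
\begin{equation}\label{Eb}
E(t)\le c(e(t)+\ell(t)).
\end{equation}

\textit{Step 2: The convexity inequality.} By convexity, $E(\tau)-E(t)\ge\int\zeta^2S(t):D(v(\tau)-v(t))\,dx$. We use \eqref{test} with
\[
\xi=\int_t^\tau V(\theta)\,d\theta=v(\tau)-v(t)+\int_t^\tau\na\Pi_1(\theta)\,d\theta .
\]
For all $t,\tau$ in a subset of $I_{r_2}$ of full measure, in either order, we obtain
\begin{equation}\label{convex}
E(\tau)-E(t)\ge-\int_t^\tau\!\!\int\Big((\zeta V+Z)(t)\cdot\zeta V(\theta)+\zeta^2S(t):\na^2\Pi_1(\theta)\Big)\,dx\,d\theta .
\end{equation}
The inner integral is bounded, so $E$ has a Lipschitz representative. Dividing by $\tau-t$ and letting $\tau\to t$ from both sides, we find for a.e.\ $t$ that
\[
E'=-\int\big((\zeta V+Z)\cdot\zeta V+\zeta^2S:\na^2\Pi_1\big)\,dx .
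\]
By \eqref{start} there is $t_0\in(-r_2^2,-\rho_2^2)$ with $E(t_0)\le c/d$. Let $J=(t_0,r_2^2)$ and $K=\operatorname{ess\,sup}_J\int\zeta^2|S|\,dx$. Then
\begin{equation}\label{Ed}
E'+e^2\le\ell e+Km\qquad\text{a.e.\ in }J .
\end{equation}
We integrate this from $t_0$, and use $K\le c(\sup_JE)^{1/p'}$, Young's inequality and \eqref{lm}. The result is
\begin{equation}\label{L2}
\sup_JE+K+\int_Je^2\,dt\le cd^{-\gamma}(1+X(r_2))^2 .
\end{equation}

\textit{Step 3: Integrability of $e$.} For a.e.\ $t\in J$ and all $\tau\in J$ with $\tau>t$, \eqref{Ed} and \eqref{convex} give
\[
\int_t^\tau e^2\le E(t)-E(\tau)+\int_t^\tau(\ell e+Km)\le(e(t)+\ell(t))\int_t^\tau e+\int_t^\tau\ell e+2K\int_t^\tau m .
\]
Redefine $e$, $\ell$ and $m$ to be zero outside $J$. By the Cauchy--Schwarz inequality, $y=(\fint_t^\tau e^2)^{1/2}$ satisfies
\[
y^2\le\big(e(t)+2(M^+\ell^2)^{\frac12}(t)\big)y+2KM^+m(t).
\]
Increasing $\tau$ beyond $J$ only decreases $y$. Hence
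\begin{equation}\label{max}
(M^+e^2)^{\frac12}\le e+\psi\quad\text{a.e.\ in }J,\qquad\psi=2(M^+\ell^2)^{\frac12}+(2KM^+m)^{\frac12}.
\end{equation}

Take $\chi$ with $\chi=0$ on $(-\infty,t_0]$, $\chi=1$ on $[-r_1^2,\infty)$ and $0\le\chi'\le c/d$. For $t<\theta<\tau$ we have $\chi(\theta)\le\chi(t)+c((\tau-t)/d)^{1/2}$. Minkowski's inequality and \eqref{max} show that
\[
\big(M^+(\chi e)^2\big)^{\frac12}(t)\le\chi(t)e(t)+\psi(t)+cd^{-\frac12}(1+|t|)^{-\frac12}\|e\|_{L^2}
\]
for a.e.\ $|t|\le5$. For $|t|>5$ the last term alone is an upper bound, since $e$ is supported in $[-4,4]$. We take norms in $L^{2q}(\RR)$ and use the first inequality in \eqref{sun}:
\[
(q')^{\frac1{2q}}\|\chi e\|_{L^{2q}}\le\|\chi e\|_{L^{2q}}+\|\psi\|_{L^{2q}}+cd^{-\frac12}\|e\|_{L^2}.
\]
The first term on the right is finite and can be absorbed. The other two are estimated by \eqref{sun}, \eqref{lm} and \eqref{L2}. We arrive at
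\begin{equation}\label{eb}
\|e\|_{L^{2q}(I_{r_1})}\le cd^{-\gamma}(1+X(r_2)).
\end{equation}

\textit{Step 4: Estimate on time slices.} For a.e.\ $t\in I_{r_1}$, \eqref{Eb} gives $\|S(t)\|_{L^{p'}(B_{\rho_1})}\le c(e+\ell)^{1/p'}$. Lemma~\ref{slice}, applied to \eqref{Veq} in $B_{\rho_1}$, then gives
\begin{equation}\label{Sb}
\|S(t)\|_{L^\beta(B_{r_1})}\le cd^{-\gamma}(1+e(t)+\ell(t)).
\end{equation}
We use H\"older's inequality if $p'\ge2$, and interpolate between $L^{p'}$ and $L^\beta$ if $p'<2$. In both cases
\[
\|S(t)\|_{L^2(B_{r_1})}\le cd^{-\gamma}(1+e(t)+\ell(t))^\vartheta
\]
with some $\vartheta=\vartheta(p,\beta)<1$. By \eqref{lm}, \eqref{eb} and Young's inequality,
\[
X(r_1)\le cd^{-\gamma}(1+X(r_2))^\vartheta\le\tfrac12X(r_2)+cd^{-\frac\gamma{1-\vartheta}} .
\]
Lemma~\ref{iter} gives $X(\frac32)\le c$. With $r_1=1$ and $r_2=\frac32$, the estimates \eqref{lm}, \eqref{eb} and \eqref{Sb} now bound $S$ in $L^{2q}(I_1;L^\beta(B_1))$. This is the assertion.
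\end{proof}

Since $\sigma<\min\{2s_0,\bar\sigma\}$, Lemma~\ref{double} bounds $Dv$ in $L^\sigma(Q_1)$. Korn's inequality and \eqref{start} give $\|\na v\|_{L^\sigma(Q_1)}\le c$. Together with Lemma~\ref{compare}, this proves Proposition~\ref{prop2}.

\section{The proof of Theorems~\ref{thmHI} and~\ref{thmCZ}}

We pass from an exponent $s_1$ to a larger exponent $s$ in two cases.
\begin{itemize}
\item[(A)] Condition \eqref{meas} holds and $p=s_1<s\le p+\ep_0$, where $\ep_0\le1$ is chosen below.
\item[(B)] Condition \eqref{law} holds, $n\in\{2,3\}$, $p<s_1<s<\min\{2s_1,s_*\}$, and Theorem~\ref{thmCZ} holds for all exponents in $[p,s_1]$.
\end{itemize}
For $k\ge1$ we use the truncated power
\[
\Psi(\tau)=\tau^{s_1}\min\{\tau,k\}^{s-s_1}.
\]
The function $\tau^{-s_1}\Psi(\tau)$ is nondecreasing and $\tau^{-s}\Psi(\tau)$ is nonincreasing.

\begin{proposition}\label{step}
Assume \textup{(A)} or \textup{(B)}. Let $u$ be a weak solution to \eqref{sys} with
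\[
\|u\|_{L^\infty(I_2;L^2(B_2))}+\|\na u\|_{L^{s_1}(Q_2)}+\|F\|_{L^{s_1}(Q_2)}\le M_1 .
\]
Then for all $k\ge1$ and $1\le r_1<r_2\le2$,
\begin{equation}\label{modular}
\iint_{Q_{r_1}}\Psi(|\na u|)\,dz\le\frac14\iint_{Q_{r_2}}\Psi(|\na u|)\,dz+C\iint_{Q_{r_2}}\Psi(|F|)\,dz+\frac C{(r_2-r_1)^\gamma}.
\end{equation}
The constants $C$ and $\gamma$ depend only on $\data$, $s_1$, $s$, $M_1$ and, in case \textup{(B)}, on $\omega_b$.
\end{proposition}

We fix $r_1$ and $r_2$, and write $d=r_2-r_1$ and $r'=\frac12(r_1+r_2)$. In this section $C$ and $\gamma$ have the dependence just stated, and constants called $c$ are independent of $M_1$ and $\omega_b$.

\subsection{Local pressure}
The next lemma is a version of the decomposition in \cite{W}.

\begin{lemma}\label{pressure}
Let $T=S-\mA(F)$ and $\pi=\mP(T\mathbf 1_{B_{r_2}})$. There is a field $H$ with $|H|+|\na H|\le Cd^{-n-2}$ in $Q_{r'}$ such that, with
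\[
w=u+H,\qquad f=|F|+|\na H|,
\]
the quadruple $(w,T,\pi,f)$ is admissible in $Q_{r'}$. Under \eqref{law} it has coefficient $b$.
\end{lemma}

\begin{proof}
For $t_0,t$ in a set of full measure, and all solenoidal $\xi\in C_0^\infty(B_2)$, the weak formulation gives $\int(u(t)-u(t_0))\cdot\xi\,dx=-\int_{t_0}^t\int T:\na\xi\,dx\,d\theta$. Fix $t_0$ and define a distribution in $B_{r_2}$ by
\[
H(t)=u(t_0)-u(t)+\dv\int_{t_0}^t(T-\pi I)\,d\theta .
\]
It annihilates solenoidal test fields, so its curl vanishes. Its divergence vanishes because $\Delta\pi=\dv\dv T$ in $B_{r_2}$. Hence $H(t)$ is harmonic, and in $B_{r'}$ it equals its convolution with a radial mollifier of radius $d/4$. This gives
\[
|H|+|\na H|\le cd^{-n-2}\big(\|u\|_{L^\infty(I_2;L^1(B_2))}+\|T\|_{L^1(Q_2)}+\|\pi\|_{L^1(Q_2)}\big)\le Cd^{-n-2}.
\]
Equation \eqref{adm1} holds by the definition of $H$. The inequalities \eqref{adm2} follow from \eqref{meas}, $|\na w-\na u|\le f$ and
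\[
T:\na w\ge\nu|Du|^p-L|Du|^{p-1}f-f^{p-1}|\na w| .
\]
Finally, \eqref{adm3} follows from $|\mA(\xi)-\mA(\xi')|\le c|\xi-\xi'|^\alpha(|\xi|+|\xi'|)^{p-1-\alpha}$.
\end{proof}

We use the following form of the Marcinkiewicz theorem. Let $\mathcal T$ be sublinear and bounded on $L^r(\RR^n)$ for all $1<r<\infty$. Let $1<a_1\le a_2<\infty$, and suppose that $\tau^{-a_1}\Phi(\tau)$ is nondecreasing and $\tau^{-a_2}\Phi(\tau)$ is nonincreasing. Then
\begin{equation}\label{marc}
\int\Phi(|\mathcal Th|)\,dx\le c(\mathcal T,a_1,a_2)\int\Phi(|h|)\,dx .
\end{equation}
Indeed, one splits $h$ at height $\la$, uses the weak type bounds for one exponent below $a_1$ and one above $a_2$, and integrates against $\Phi'(\la)\,d\la$. Applying this on time slices with $\mathcal T=\mP$ and $\Phi(\tau)=\Psi(\tau^{1/(p-1)})$, we obtain
\begin{equation}\label{pib}
\iint_{Q_{r'}}\Psi\big(|\pi|^{\frac1{p-1}}\big)\,dz\le c\iint_{Q_{r_2}}\big(\Psi(|\na u|)+\Psi(|F|)\big)\,dz .
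\end{equation}
Here $c$ depends only on $\data$ and an upper bound for $s$.

\subsection{Stopping time and covering argument}
Let $\mu=p-2$ if $p\ge2$, and $\mu=\frac{n(2-p)}2$ if $p<2$. The condition $p>\frac{2n}{n+2}$ gives $\mu<p$.

\begin{lemma}\label{stop}
Let $a\ge p$, $0\le g\in L^a(Q_{r'})$, $0<R\le d/2$ and
\[
\la>\la_1=\Big(1+c(n)R^{-n-2}\iint_{Q_{r'}}g^a\,dz\Big)^{\frac1{a-\mu}} .
\]
There is a countable family of cylinders $\mathcal Q_i=Q^\la_{\rho_i}(z_i)$ with the following properties.
\begin{itemize}
\item[(i)] $125\mathcal Q_i\subset Q_R(z_i)\subset Q_{r'}$.
\item[(ii)] The $5\mathcal Q_i$ are pairwise disjoint, and the $25\mathcal Q_i$ cover almost all of $Q_{r_1}\cap\{g>\la\}$.
\item[(iii)] $\fint_{\mathcal Q_i}g^a\,dz=\la^a$, and $\fint_{j\mathcal Q_i}g^a\,dz\le\la^a$ for $1\le j\le125$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\rho_*=R\min\{1,\la^{(p-2)/2}\}$. For $z\in Q_{r_1}$ we have $Q^\la_{\rho_*}(z)\subset Q_R(z)\subset Q_{r'}$ and $|Q_{\rho_*}^\la|=|Q_R|\la^{-\mu}$. Thus, for $\rho_*/125\le\rho\le\rho_*$,
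\[
\fint_{Q_\rho^\la(z)}g^a\,dz\le c(n)R^{-n-2}\la^\mu\iint_{Q_{r'}}g^a\,dz<\la^a .
\]
For a.e.\ $z$ with $g(z)>\la$, this mean exceeds $\la^a$ when $\rho$ is small. By continuity there is a largest $\rho_z<\rho_*/125$ at which it equals $\la^a$. For fixed $\la$ the intrinsic cylinders are the balls of a metric. The claim follows from Vitali's covering lemma applied to the cylinders $Q^\la_{5\rho_z}(z)$.
\end{proof}

\subsection{Final proof of the gradient estimate}

\begin{proof}[Proof of Proposition~\ref{step}]
Let $(w,T,\pi,f)$ be given by Lemma~\ref{pressure}.

\textit{Case} (A). Write $\ep=s-p$. For $\delta\in(0,1)$ to be chosen, put
\[
h=\delta|\pi|^{\frac1{p-1}}+\delta^{-1}f,\qquad g=|\na w|+h .
\]
Here $c$ depends only on $\data$, and $c_\delta$ only on $\data$ and $\delta$. Apply Lemma~\ref{stop} with $a=p$ and $R=d/2$. By (iii), Proposition~\ref{prop1} applies after $\mathcal Q_i$ is scaled to $Q_1$. Hence
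\[
\la^p|\mathcal Q_i|=\iint_{\mathcal Q_i}g^p\,dz\le c\delta^\alpha\la^p|\mathcal Q_i|+c_\delta\la^{p-1}\iint_{5\mathcal Q_i}|\na w|\,dz+c\iint_{\mathcal Q_i}h^p\,dz .
\]
We require $c\delta^\alpha\le\frac14$ and absorb the first term. After enlarging the constants, we also absorb the integrals over $\{|\na w|\le\la/c_\delta\}$ and $\{h\le\la/c\}$. By (ii) and (iii) it follows that, for $\la>\la_1$,
\begin{align*}
\iint_{Q_{r_1}\cap\{g>\la\}}g^p\,dz&\le c\sum_i\la^p|\mathcal Q_i|\\
&\le c_\delta\la^{p-1}\iint_{Q_{r'}\cap\{c_\delta|\na w|>\la\}}|\na w|\,dz+c\iint_{Q_{r'}\cap\{ch>\la\}}h^p\,dz .
\end{align*}
Multiply by $\ep\la^{\ep-1}$ and integrate over $\la_1<\la<k$. Fubini's theorem gives
\[
\iint_{Q_{r_1}}\Psi(g)\,dz\le\la_1^\ep\iint_{Q_{r_1}}g^p\,dz+\ep c_\delta\iint_{Q_{r'}}\Psi(|\na w|)\,dz+c\iint_{Q_{r'}}\Psi(h)\,dz ,
\]
which is trivially true if $k\le\la_1$. We have $|\na u|\le g$ and
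\[
\Psi(h)\le c\delta^p\Psi\big(|\pi|^{\frac1{p-1}}\big)+c_\delta\Psi(f).
\]
Using \eqref{pib} and the bound for $\na H$, we get
\[
\iint_{Q_{r_1}}\Psi(|\na u|)\,dz\le(c\delta^p+\ep c_\delta)\iint_{Q_{r_2}}\Psi(|\na u|)\,dz+c_\delta\iint_{Q_{r_2}}\Psi(|F|)\,dz+c_\delta Cd^{-\gamma}.
\]
We fix $\delta=\delta(\data)$ so that also $c\delta^p\le\frac18$, and then $\ep_0=\ep_0(\data)$ so that $\ep_0c_\delta\le\frac18$. This proves \eqref{modular}.

\textit{Case} (B). Choose $s_0$ and $\sigma$ with
\[
\max\{p,s/2\}<s_0<s_1,\qquad s<\sigma<\min\{2s_0,s_*\}.
\]
For $N\ge1$ to be chosen, let $\delta$ be given by Proposition~\ref{prop2} with $\epsilon^p=N^{-\sigma}$. Now $c$ depends only on $\data$, $s_1$ and $s$, and not on $N$ or $\delta$. Take $R_0$ with $\omega_b(R_0)\le\delta$, and apply Lemma~\ref{stop} with
\[
g=|\na w|+|\pi|^{\frac1{p-1}}+\delta^{-1}f,\qquad a=s_0,\qquad R=\min\{R_0,d/2\}.
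\]
Since $s_0<s_1$, we have $\la_1\le C_Nd^{-\gamma}$, where $C_N$ may also depend on $N$.

We scale $25\mathcal Q_i$ to $Q_1$. By (i) and (iii), Proposition~\ref{prop2} applies to the scaled quadruple. Where the scaled gradient exceeds $N$, either $|\na v|>N/2$ or it differs from $\na v$ by more than $1/2$. Chebyshev's inequality therefore gives
\[
|25\mathcal Q_i\cap\{|\na w|>N\la\}|\le c(N^{-\sigma}+\epsilon^p)|\mathcal Q_i|\le cN^{-\sigma}|\mathcal Q_i| .
\]
By (iii), $\la^{s_0}|\mathcal Q_i|\le2\iint_{\mathcal Q_i\cap\{2g>\la\}}g^{s_0}dz$. Summing over $i$, we obtain for $\la>\la_1$ that
\[
|Q_{r_1}\cap\{|\na w|>N\la\}|\le cN^{-\sigma}\la^{-s_0}\iint_{Q_{r'}\cap\{2g>\la\}}g^{s_0}\,dz .
\]
We integrate this against $\Psi'(\la)\,d\la$, and use
\[
\Psi(\tau)\le N^s\Psi(\tau/N),\qquad\int_0^\tau\Psi'(\la)\la^{-s_0}\,d\la\le\frac s{s_1-s_0}\,\tau^{-s_0}\Psi(\tau).
\]
It follows that
\[
\iint_{Q_{r_1}}\Psi(|\na w|)\,dz\le cN^s\la_1^s+cN^{s-\sigma}\iint_{Q_{r'}}\Psi(g)\,dz .
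\]
By \eqref{pib} and the bound for $\na H$,
\[
\iint_{Q_{r_1}}\Psi(|\na u|)\,dz\le cN^{s-\sigma}\iint_{Q_{r_2}}\Psi(|\na u|)\,dz+C_N\iint_{Q_{r_2}}\Psi(|F|)\,dz+C_Nd^{-\gamma}.
\]
As $s<\sigma$, we can fix $N$ with $cN^{s-\sigma}\le\frac14$. This proves \eqref{modular}.
\end{proof}

The integrals in \eqref{modular} are finite because $\Psi(\tau)\le k^{s-s_1}\tau^{s_1}$. We apply Lemma~\ref{iter} and let $k\to\infty$. Under the assumptions of Proposition~\ref{step} we obtain
\begin{equation}\label{final}
\iint_{Q_1}|\na u|^s\,dz\le C\Big(1+\iint_{Q_2}|F|^s\,dz\Big).
\end{equation}
In case (A) this is Theorem~\ref{thmHI}. In particular, Theorem~\ref{thmCZ} holds for $s\le p+\ep_0$.

Suppose now that Theorem~\ref{thmCZ} holds for all exponents in $[p,s_1]$, where $p<s_1<s_*$, and let $s_1<s<\min\{2s_1,s_*\}$. The scaling \eqref{scal} with $\la=1$ and $\rho\le1$ does not increase $\omega_b$. By scaling and covering, the theorem for $s_1$ bounds $\na u$ in $L^{s_1}(Q_{3/2})$. For $z\in Q_1$ we may therefore scale $Q_{1/2}(z)$ to $Q_2$ and apply \eqref{final} in case (B). Covering $Q_1$ by finitely many cylinders $Q_{1/4}(z)$, we obtain the theorem for $s$. Every exponent below $s_*$ is reached in finitely many such steps. This proves Theorem~\ref{thmCZ}.

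\section{The proof of Theorem~\ref{thmG}}

We may assume that $F\in L^s(\RR^{n+1})$. Fix $A>\|F\|_{L^s}$. For $\la>0$ define $\rho$ by
\[
\la^{s+2-p}\rho^{n+2}=A^s,
\]
and let $\tilde u$ and $\tilde F$ be given by \eqref{scal} with $z_0=0$. Then $\|\tilde F\|_{L^s}\le1$ and
\[
\|\tilde u\|^2_{L^\infty_tL^2_x}+\|\na\tilde u\|_{L^p}^p=\frac{\|u\|^2_{L^\infty_tL^2_x}+\|\na u\|_{L^p}^p}{\la^2\rho^{n+2}} .
\]
The denominator equals $A^s\la^{p-s}$ and tends to infinity as $\la\to0$. For small $\la$ we can thus apply Theorem~\ref{thmHI} or Theorem~\ref{thmCZ} to $\tilde u$ with $M=2$. Scaling back, we obtain
\[
\iint_{Q_\rho^\la}|\na u|^s\,dz\le c(\data,s)A^s .
\]
As $\la\to0$ we have $\rho\to\infty$. Moreover, $\la^{2-p}\rho^2$ is a constant multiple of $\la^{(n(2-p)-2s)/(n+2)}$, which tends to infinity because $n(2-p)<2p<2s$. Hence the cylinders exhaust $\RR^{n+1}$. The theorem follows by letting $\la\to0$ and then $A\to\|F\|_{L^s}$.

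\section{Proof of Corollary~\ref{corNS}}

Define $F_1$ by $\mA(F_1)=\mA(F)+\kappa u\otimes u-S'$. Then $u$ solves \eqref{sys} with $F_1$ in place of $F$. We treat $\kappa>0$. If $\kappa=0$, the terms containing $|u|$ below are absent. The assumption on $p$ means that $\frac2{p-1}\le\frac{n+2}n$. For every $\epsilon\in(0,1)$ we therefore have
\begin{equation}\label{F1}
|F_1|\le c|F|+c|u|^{\frac{n+2}n}+\epsilon|\na u|+c_\epsilon .
\end{equation}

As in Section~4, it suffices to pass from $\na u\in L^{s_1}_{\rm loc}$ to $\na u\in L^s_{\rm loc}$ in the cases (A) and (B). The scaling \eqref{scal} with $\la=1$ only changes the value of $\kappa$. So we may assume that $\na u\in L^{s_1}(Q_2)$ and $F\in L^s(Q_2)$, and we must show that $\na u\in L^s(Q_1)$. The Gagliardo--Nirenberg inequality gives $|u|^{(n+2)/n}\in L^{s_1}(Q_2)$. Hence $F_1\in L^{s_1}(Q_2)$, and \eqref{modular} holds with $F_1$. Its constants do not depend on $k$, $\epsilon$ or the radii.

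By Lemma~\ref{pressure}, $u=w-H$ in $Q_{7/4}$ with $H$ bounded. As in the proof of Lemma~\ref{normal}, $w$ is continuous on $\overline{I_{3/2}}$ with values in $L^2(B_{3/2})$. Hence there is $R_\epsilon\in(0,1)$ such that $\|u(t)\|_{L^2(B)}\le\epsilon$ for a.e.\ $t\in I_{3/2}$ and all balls $B\subset B_{3/2}$ of radius at most $R_\epsilon$.

Let $1\le r_1<r_3\le\frac32$, $r_2=\frac12(r_1+r_3)$ and $R=\min\{R_\epsilon,r_3-r_2\}$. Let $\mathcal M$ be the Hardy--Littlewood maximal function of $|\na u|\mathbf 1_{B_{r_3}}$ in the space variable. We argue as in \cite{H}. Comparing $u(x,t)$ with its mean over $B_r(x)$, we have
\[
|u|\le cr\mathcal M+c\epsilon r^{-\frac n2}\qquad\text{a.e.\ in }Q_{r_2},\quad\text{for all }0<r\le R .
\]
The choice $r=\min\{R,(\epsilon/\mathcal M)^{2/(n+2)}\}$ gives
\[
|u|^{\frac{n+2}n}\le c\epsilon^{\frac2n}\mathcal M+cR^{-\frac{n+2}2}.
\]
We insert this into \eqref{F1} and apply \eqref{marc} to the maximal operator. Then \eqref{modular} becomes
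\[
\iint_{Q_{r_1}}\Psi(|\na u|)\,dz\le\Big(\frac14+C\epsilon^{\frac2n}\Big)\iint_{Q_{r_3}}\Psi(|\na u|)\,dz+C\iint_{Q_2}|F|^s\,dz+\frac{C_\epsilon}{(r_3-r_1)^\gamma},
\]
where $C$ is independent of $\epsilon$, and no constant depends on $k$, $r_1$ or $r_3$. Fix $\epsilon$ with $C\epsilon^{2/n}\le\frac14$. Applying Lemma~\ref{iter} and letting $k\to\infty$, we conclude that $\na u\in L^s(Q_1)$.

\end{document}
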